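\documentclass[11pt]{amsart}

\usepackage{fullpage}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\II}{II}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}

\title{Fundamental groups of Ricci-positive manifolds of bounded dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper we determine which collections of finitely generated groups occur as fundamental groups of Ricci-positive manifolds of a single dimension. The restriction found by Kapovitch and Wilking is the only one, apart from finiteness in the closed case. The main step is to show that a finite nilpotent group having a central series with $k\ge1$ cyclic factors is the fundamental group of a closed Ricci-positive manifold in every dimension $n\ge k+3$. This dimension is optimal to within $3$. The manifolds remain Ricci-positive after connected sum with any number of simply connected products of spheres. The proof alternates two operations on weighted manifolds with convex boundary: removing handles of index at least $3$, and passing to a circle bundle.
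\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and Main Results}

By the surgery theorem of Gromov--Lawson \cite{GL} and Schoen--Yau \cite{SchY}, positive scalar curvature places no restriction on the fundamental group of a closed manifold of dimension at least $4$. For positive Ricci curvature, the fundamental group is the main known source of further obstructions. It is finite by Myers' Theorem, so a Ricci-positive connected sum has at most one summand that is not simply connected. Building on work of Perelman \cite{Per}, Burdick \cite{Bu} produced Ricci-positive metrics on connected sums of one lens space with any number of iterated sphere bundles, and Reiser \cite{Re} enlarged the list of simply connected summands. The fundamental groups of these examples are cyclic. We ask which groups can take their place, and more generally \emph{which groups are fundamental groups of Ricci-positive manifolds of a given dimension.}

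If the dimension may depend on the group, the answer is known. A finite group $G$ is the fundamental group of $SU(N)/G$ for large $N$. Wei \cite{Wei} and Wilking \cite{Wil} showed that every finitely generated virtually nilpotent group is the fundamental group of a complete Ricci-positive manifold. In a fixed dimension there is a strong restriction. We say that a group $N$ is \emph{nilpotent of length at most $k$} if it has a central series
$$1=N_0\le N_1\le \dots\le N_k=N$$
with all factors $N_i/N_{i-1}$ cyclic. In the terminology of \cite{KW}, $N$ has a nilpotent basis of length $k$. This property passes to quotients. After rescaling, the Margulis lemma of Kapovitch and Wilking therefore gives the following.

\begin{theorem}[{\cite[Theorem 1]{KW}}]\label{KW}
There is a constant $C(n)$ with the following property. If $M^n$ is complete with $\Ric\ge0$ and $\pi_1(M)$ is finitely generated, then $\pi_1(M)$ has a subgroup of index at most $C(n)$ that is nilpotent of length at most $n$.
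\end{theorem}

It has been unclear how many of the groups allowed by Theorem \ref{KW} really occur. For nonnegative sectional curvature, Fukaya and Yamaguchi \cite{FY} conjectured that there is even an \emph{abelian} subgroup of bounded index. The same question for closed Ricci-positive manifolds was answered in the negative by Bru\`e, Naber and Semola \cite{BNS2}, who realized a sequence of groups containing finite Heisenberg groups in one fixed dimension. Theirs is the closest earlier work known to us.

Our first result is the converse of Theorem \ref{KW}. Call a collection of groups \emph{uniformly virtually nilpotent} if there are numbers $d$ and $k$ such that each member has a subgroup of index at most $d$ that is nilpotent of length at most $k$.

\begin{mainthm}\label{classification}
Let $\mathcal G$ be a collection of finitely generated groups. There is an $n$ such that every member of $\mathcal G$ is the fundamental group of
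\begin{enumerate}
\item a closed $n$-manifold with $\Ric>0$, if and only if $\mathcal G$ is uniformly virtually nilpotent and its members are finite;
\item a closed $n$-manifold with $\Ric\ge0$, if and only if $\mathcal G$ is uniformly virtually nilpotent and its members are virtually abelian;
\item a complete $n$-manifold with $\Ric>0$, if and only if $\mathcal G$ is uniformly virtually nilpotent.
\end{enumerate}
\end{mainthm}

All three parts reduce to the case of a finite nilpotent group. In that case we obtain nearly the best possible dimension, together with connected sums.

\begin{mainthm}\label{main}
Let $G$ be a finite nilpotent group of length at most $k$, where $k\ge1$, and let $n\ge k+3$. There is a closed manifold $M^n$ with $\pi_1(M)\cong G$ that admits a metric of positive Ricci curvature. Moreover,
$$M\,\#\,\Pi_1\,\#\cdots\#\,\Pi_r$$
admits a metric of positive Ricci curvature for any $n$-manifolds $\Pi_1,\dots,\Pi_r$ that are products of spheres of dimension at least $2$.
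\end{mainthm}

A nilpotent group is built by central extensions, so it is natural to build $M$ as a tower of circle bundles. A circle bundle over a closed Ricci-positive manifold is indeed Ricci-positive if its fundamental group is finite \cite{BB,GPT}. But a central extension by $\Z/a$ is classified by a class with $\Z/a$ coefficients, while a circle bundle requires an integral lift of this class. The obstruction to lifting lies in $H^3$, and it is already nonzero for the Heisenberg extension over a product of two lens spaces. We remove the obstruction by cutting the manifold down to a neighborhood of its $2$-skeleton before each step. The curvature cost of cutting is paid by an auxiliary circle, and one such circle serves for all the steps.

\subsection{Applications}

A $p$-group has no proper subgroup of index less than $p$. So for large $p$, Theorems \ref{KW} and \ref{main} determine the least dimension in which a given $p$-group occurs to within $3$.

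\begin{corollary}
Let $n\ge4$, let $p>C(n)$ be a prime, and let $G$ be a finite $p$-group. If $G$ has length at most $n-3$, and in particular if $|G|\le p^{n-3}$, then $G$ is the fundamental group of a closed Ricci-positive $n$-manifold. If $G$ does not have length at most $n$, then it is not the fundamental group of any complete $n$-manifold with $\Ric\ge0$.
\end{corollary}

Now let $\Z/p$ act on $(\Z/p)^c$ by a single unipotent Jordan block, where $p\ge c$. The semidirect product has order $p^{c+1}$ and nilpotency class $c$. Letting $p\to\infty$ gives the following.

\begin{corollary}
For every $c\ge2$ and every $D$ there is a closed Ricci-positive manifold of dimension $c+4$ whose fundamental group has no subgroup of index at most $D$ that is nilpotent of class less than $c$.
\end{corollary}

Thus the Ricci analogue of the Fukaya--Yamaguchi conjecture fails in every dimension $n\ge6$. It cannot be repaired by replacing ``abelian'' with any bound on the nilpotency class that is independent of $n$.

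We do not claim that the constant $3$ in Theorem \ref{main} is best possible. We do not treat groups that are not finitely generated, which also occur \cite{BNS1}. Nor do we settle whether the connected sum of two arbitrary simply connected Ricci-positive manifolds is Ricci-positive.

\section{Outline}\label{outline}

\subsection{The Work of Sha and Yang}\label{outline:pages}

Sha and Yang \cite{SY} constructed Ricci-positive metrics by performing surgery on a very small sphere factor in a product. When that factor is a circle, surgery on $V\times S^1$ produces $\partial(W\times D^2)$, where $W$ is $V$ with a ball removed. This is the open book with page $W$ and trivial monodromy. We will work with the page and form the open book only at the very end.

For a metric $g$ and a positive function $u$ on $W$, put
$$Q(g,u)=\Ric_g-\frac{\nabla^2u}{u}.$$
This is the Bakry--\'Emery Ricci tensor with one extra dimension. The Ricci tensor of $g+u^2d\theta^2$ on $W\times S^1$ is $Q(g,u)-u\,\Delta u\,d\theta^2$. Hence this metric is Ricci-positive exactly when
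\begin{equation}\label{positive}
Q(g,u)>0\quad\text{and}\quad \Delta u<0 .
\end{equation}
Throughout, a boundary is \emph{convex} if its second fundamental form with respect to the outward unit normal $\nu$ is positive definite.

\begin{definition}
Let $W$ be a compact connected manifold with nonempty boundary. A \textbf{page metric} on $W$ is a pair $(g,u)$, with $u>0$ on all of $W$, such that \eqref{positive} holds and $\partial W$ is convex in $(W,g)$.
\end{definition}

There is no condition on $\partial_\nu u$, and $\partial W$ may be disconnected. The following theorem turns pages into closed manifolds.

\begin{mainthm}\label{closing}
If $W$ admits a page metric, then $\partial(W\times D^2)=(W\times S^1)\cup(\partial W\times D^2)$ admits a metric of positive Ricci curvature.
\end{mainthm}

By van Kampen's theorem, the fundamental group of $\partial(W\times D^2)$ is $\pi_1(W)$. In this language the Sha--Yang surgery reads as follows.

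\begin{prop}\label{start}
If $V^m$ is a closed connected Ricci-positive manifold with $m\ge3$, then the complement of an open ball in $V$ admits a page metric.
\end{prop}

We need two ways to make new pages from old ones. The first is a fiberwise form of Proposition \ref{start}.

\begin{mainthm}\label{handles}
Suppose that $W$ is obtained from $W'$ by attaching handles of index at least $3$. If $W$ admits a page metric, then so does $W'$.
\end{mainthm}

The warping functions in its proof are adapted from \cite{SY}; see also \cite{Wr}. The use of a weight to make a change of topology local appears in the work of Hupp--Naber--Wang \cite{HNW} and Reiser--Tripaldi \cite{RT}. The second operation is a version with boundary of the theorem of B\'erard-Bergery \cite{BB} and Gilkey--Park--Tuschmann \cite{GPT}.

\begin{prop}\label{bundle}
Let $P\to W$ be a principal circle bundle with nonzero real Euler class. If $W$ admits a page metric, then so does $P$.
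\end{prop}

\subsection{Topological Decompositions}\label{outline:top}

We assume the four statements of Section \ref{outline:pages} for the rest of Section \ref{outline}. The next lemma says that each central extension costs one dimension.

\begin{lemma}\label{extension}
Let $W^m$ admit a page metric, where $m\ge3$ and $H=\pi_1(W)$ is finite. Let
$$1\to\Z/a\to\widetilde H\to H\to1$$
be a central extension, where $a\ge1$. Then some manifold $P^{m+1}$ with $\pi_1(P)\cong\widetilde H$ admits a page metric.
\end{lemma}

\begin{proof}
Choose a handle decomposition of $W$ with one $0$-handle, ordered by index. Introduce a trivially attached $2$-handle together with a cancelling $3$-handle. Let $W'$ be the union of the handles of index at most $2$. By Theorem \ref{handles}, $W'$ admits a page metric. It is homotopy equivalent to the $2$-complex of a presentation
$$H=\langle x_1,\dots,x_s\mid r_0,r_1,\dots,r_l\rangle$$
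in which $r_0$ is the empty word.

Let $\zeta$ generate $\Z/a$, and lift each $x_i$ to $\tilde x_i\in\widetilde H$. Choose integers $e_j$ with $r_j(\tilde x_1,\dots,\tilde x_s)=\zeta^{e_j}$, taking $e_0=a$. On a $2$-complex every $2$-cochain is a cocycle. So the numbers $e_j$ define the Euler class of a principal circle bundle $P\to W'$. With a suitable orientation of the fiber $z$, van Kampen's theorem gives
$$\pi_1(P)=\langle x_1,\dots,x_s,z\mid [x_i,z]=1,\ r_j=z^{e_j}\rangle .$$
The assignment $x_i\mapsto\tilde x_i$, $z\mapsto\zeta$ defines a surjection $\pi_1(P)\to\widetilde H$. The relation for $j=0$ says that $z^a=1$, and $\pi_1(P)/\langle z\rangle=H$. Thus $|\pi_1(P)|\le a|H|=|\widetilde H|$, and the surjection is an isomorphism.

The $2$-cell of $r_0$ is a sphere on which the Euler class takes the value $a\ne0$. So Proposition \ref{bundle} applies.
\end{proof}

For the connected sums we use the following decomposition. Here $\natural$ denotes boundary connected sum.

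\begin{lemma}\label{products}
Let $W^m$ admit a page metric, and let $U^m=S^{a_1}\times\dots\times S^{a_s}\times D^{b-1}$ with $a_i\ge2$ and $b\ge2$. Then $W\natural U$ admits a page metric.
\end{lemma}

\begin{proof}
We use induction on $s$. If $s=0$, then $W\natural U\cong W$. Otherwise write $U=Y\times S^{a_s}\times D^{b-1}$. Choose a disk $D^{b-2}\subset\partial D^{b-1}$ so that $Y\times S^{a_s}\times D^{b-2}$ misses the site of the boundary connected sum, and attach $Y\times D^{a_s+1}\times D^{b-2}$ along it. The result is $W\natural(Y\times D^{a_s+b-1})$, which admits a page metric by induction. A handle decomposition of $Y$ splits the attached piece into handles of index at least $a_s+1\ge3$. Now apply Theorem \ref{handles}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By adding trivial factors to a central series $1=G_0\le\dots\le G_k=G$, we may assume that $k=n-3$. The group $G/G_{k-1}$ is cyclic, so it is the fundamental group of a $3$-dimensional lens space, possibly $S^3$. By Proposition \ref{start}, this lens space with a ball removed admits a page metric. Apply Lemma \ref{extension} to the central extensions $G/G_{i-1}\to G/G_i$ for $i=k-1,\dots,1$. We obtain a manifold $W^{k+2}$ with fundamental group $G$ that admits a page metric. By Theorem \ref{closing}, the $n$-manifold $M=\partial(W\times D^2)$ is Ricci-positive, and $\pi_1(M)\cong G$.

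Each $\Pi_i$ has the form $\partial(U_i\times D^2)$ with $U_i$ as in Lemma \ref{products}. So $W\natural U_1\natural\cdots\natural U_r$ admits a page metric. The boundary of its product with $D^2$ is $M\#\Pi_1\#\cdots\#\Pi_r$, and Theorem \ref{closing} applies again.
\end{proof}

\subsection{Reduction to Finite Nilpotent Groups}

The deduction of Theorem \ref{classification} from Theorem \ref{main} uses product and induced actions in the manner of Wilking \cite{Wil}. For part (3) we also need Wei's theorem \cite{Wei} with a dimension bound that depends only on $\dim L$.

\begin{prop}\label{wei}
For every $l$ there is a $p=p(l)\ge2$ with the following property. If $L$ is a simply connected nilpotent Lie group of dimension $l$, then $L\times\R^{p+1}$ has a complete Ricci-positive metric that is invariant under left translation by $L$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{classification}]
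The conditions are necessary by Theorem \ref{KW}, Myers' Theorem, and the splitting theorem \cite{CG}. For sufficiency it is enough to bound the dimension in terms of $d$ and $k$, because we may then take products with spheres of dimension at least $2$. All actions below are isometric.

We begin with a remark on subgroups of finite index. Suppose that $N\le\Gamma$ has index $e\le d$ and acts freely and properly on a complete simply connected Ricci-positive manifold $Z$. Then $\Gamma$ acts by right translation on
$$Z^e\cong\{\varphi:\Gamma\to Z\ :\ \varphi(x\gamma)=x\varphi(\gamma)\text{ for all }x\in N,\ \gamma\in\Gamma\}.$$
The intersection $N_*$ of the conjugates of $N$ acts freely and properly on $Z^e$, as one sees by evaluating at $1$. The quotient $\Gamma/N_*$ embeds in the symmetric group on $e$ letters, hence in $SU(e+1)$. So $\Gamma$ acts freely and properly on the simply connected Ricci-positive manifold $Z^e\times SU(e+1)$.

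Part (1) follows from this remark and Theorem \ref{main}.

For (2), let $A\cong\Z^r$ be a normal subgroup of finite index in $\Gamma\in\mathcal G$. Comparing Hirsch lengths gives $r\le k$. The finite group $F=\Gamma/A$ satisfies the same bounds $d$ and $k$. By (1) it acts freely on a closed simply connected Ricci-positive manifold $Z$ of bounded dimension. Since $H^2(F;A\otimes\R)=0$, the translation action of $A$ on $\R^r=A\otimes\R$ extends to an affine action of $\Gamma$. This action is isometric for an $F$-invariant inner product. The diagonal action of $\Gamma$ on $Z\times\R^r$ is free, proper and cocompact.

For (3), the remark lets us assume that $\Gamma$ is nilpotent of length at most $k$. Its torsion subgroup $T$ is finite. By Malcev's theorem, $\Gamma/T$ is a lattice in a simply connected nilpotent Lie group $L$ with $\dim L\le k$. Since $\Gamma$ is residually finite, it has a finite quotient $F$ into which $T$ injects. By Theorem \ref{main}, $F$ acts freely on a closed simply connected Ricci-positive manifold $Z^{k+3}$. The diagonal action of $\Gamma$ on $Z\times L\times\R^{p+1}$ is free and proper, and Proposition \ref{wei} supplies the metric.
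\end{proof}

\subsection{Organization of Paper}

Five statements remain to be proved. Propositions \ref{bundle} and \ref{wei} are proved in Section \ref{body}. Theorem \ref{closing} is proved in Appendix \ref{app:closing}. Theorem \ref{handles} and Proposition \ref{start} are proved in Appendix \ref{app:handles}.

\section{The Bundle Metrics}\label{body}

\subsection{Circle Bundles over a Page}

\begin{proof}[Proof of Proposition \ref{bundle}]
Let $(g,u)$ be a page metric on $W$, and give $\widehat W=W\times S^1$ the Ricci-positive metric $\hat g=g+u^2d\theta^2$. We use Hodge theory with absolute boundary conditions \cite{Schw}: each real cohomology class of $\widehat W$ contains a unique closed form $F$ with
$$d^*F=0,\qquad \iota_\nu F=0\ \text{ on }\partial\widehat W .$$
Take the pullback of the class of the curvature forms of $P$. By uniqueness, $F$ is invariant under the rotations and reflections of $S^1$, so it is pulled back from $W$. Hence $F$ is the curvature of a connection form $\omega$ on $P$. By hypothesis $F\not\equiv0$.

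Write $|F|^2=\sum_{i,j}F_{ij}^2$, and define $c>0$ by
$$c\,\big(\vol\widehat W+\vol\partial\widehat W\big)=\tfrac14\int_{\widehat W}|F|^2 .$$
This is the compatibility condition for the Neumann problem
$$\Delta_{\hat g}\psi=\tfrac14|F|^2-c,\qquad\partial_\nu\psi=c .$$
After averaging, we may take the solution $\psi$ to be a function on $W$. For small $\varepsilon>0$ put
$$f=\varepsilon(1+\varepsilon^2\psi),\qquad g_\varepsilon=g+f^2\omega^2 .$$
We claim that $(g_\varepsilon,u)$ is a page metric on $P$.

The metric $g_\varepsilon+u^2d\theta^2=\hat g+f^2\omega^2$ is a Riemannian submersion over $\hat g$ with circle fibers. Let $e$ be the unit vertical vector and $X$ a unit horizontal vector. The standard formulas for such a submersion (see \cite[Chapter 9]{Besse}) give the following, with all operators taken with respect to $\hat g$.
\begin{align*}
\Ric(X,X)&=\Ric_{\hat g}(X,X)-\frac{\nabla^2f(X,X)}{f}-\frac{f^2}{2}|\iota_XF|^2=\Ric_{\hat g}(X,X)+O(\varepsilon^2),\\
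\Ric(e,e)&=-\frac{\Delta f}{f}+\frac{f^2}{4}|F|^2=c\,\varepsilon^2+O(\varepsilon^4),\\
|\Ric(X,e)|&=\frac{1}{2f^2}\big|d^*(f^3F)(X)\big|=\frac32\big|F(\nabla f,X)\big|=O(\varepsilon^3).
\end{align*}
This quadratic form is positive definite for small $\varepsilon$, so \eqref{positive} holds.

For horizontal vectors $X$ tangent to $\partial P$, the second fundamental form of $\partial P$ in $(P,g_\varepsilon)$ satisfies
$$\II(X,X)=\II_{\partial W}(X,X),\qquad \II(e,e)=\frac{\partial_\nu f}{f}>0,\qquad|\II(X,e)|=\frac f2|F(\nu,X)|=0 .$$
So $\partial P$ is convex.
\end{proof}

\subsection{Nilpotent Lie Groups}

The construction here is Wei's \cite{Wei}. We include it to record the uniformity of $p$.

\begin{proof}[Proof of Proposition \ref{wei}]
Choose a basis $X_1,\dots,X_l$ of the Lie algebra such that $[X_i,X_j]$ lies in the span of the $X_s$ with $s>\max(i,j)$. Scale the basis so that all structure constants have absolute value at most $1$. Let $g_r$ be the left-invariant metric in which the $X_i$ are orthogonal of length $h_i=(1+r^2)^{-3^i}$. Put $f=r(1+r^2)^{-1/4}$. Then $dr^2+f^2ds_p^2+g_r$ is a smooth complete metric on $L\times\R^{p+1}$.

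In the orthonormal frame $e_i=X_i/h_i$, the structure constants are at most $(1+r^2)^{-1}$ in absolute value. Hence $|\Ric_{g_r}|\le C(1+r^2)^{-2}$, where $C$ denotes a constant depending only on $l$. Also $\nabla_{e_i}e_i=0$ for $g_r$, so the diagonal tensor $\partial_rg_r$ is divergence free and $\Ric(\partial_r,e_i)=0$. For unit vectors $v$ tangent to $S^p$, the remaining nonzero entries are
\begin{align*}
\Ric(\partial_r,\partial_r)&=-p\frac{f''}{f}-\sum_i\frac{h_i''}{h_i},\\
\Ric(v,v)&=-\frac{f''}{f}+(p-1)\frac{1-f'^2}{f^2}-\sum_i\frac{f'h_i'}{fh_i},\\
\Ric(e_i,e_j)&=\Ric_{g_r}(e_i,e_j)-\delta_{ij}\Big(p\frac{f'h_i'}{fh_i}+\frac{h_i''}{h_i}+\sum_{s\ne i}\frac{h_i'h_s'}{h_ih_s}\Big).
\end{align*}
Direct computation gives $0<f'\le1$ and
$$-\frac{f''}{f}\ge\frac{1}{4(1+r^2)},\qquad-\frac{f'h_i'}{fh_i}\ge\frac{1}{1+r^2},\qquad\Big|\frac{h_i''}{h_i}\Big|+\Big(\frac{h_i'}{h_i}\Big)^2\le\frac{C}{1+r^2}.$$
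So the Ricci curvature is positive once $p$ is large in terms of $l$.
\end{proof}

\appendix

\section{Closing a Convex Boundary}\label{app:closing}

Fix a smooth, even, convex function $\tau_1:\R\to\R$ with $\tau_1''(0)>0$ and $\tau_1(x)=|x|$ for $|x|\ge1/2$. Put $\tau_\delta(x)=\delta\,\tau_1(x/\delta)$. Both appendices use this smoothing of $|x|$.

Theorem \ref{closing} and the following lemma come from the same computation, so we prove them together.

\begin{lemma}\label{mirror}
If $W$ admits a page metric, then there is a pair $(g,u)$ satisfying \eqref{positive}, with $u>0$ on $W$, such that $g$ extends by reflection to a smooth metric on the double of $W$.
\end{lemma}

The function $u$ is not required to extend by reflection.

\begin{proof}[Proof of Theorem \ref{closing} and Lemma \ref{mirror}]
Let $(g,u)$ be a page metric, and let $t$ be the distance to $\partial W$. On a collar $0\le t\le t_0$ we have $g=dt^2+g_t$ with $\dot g_t\le-2\kappa g_t$ for some $\kappa>0$. Consider pairs of the form
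$$\tilde g=dt^2+g_{\tau(t)},\qquad\sigma(t)=\frac1L\sin\big(L(t+a)\big),$$
where $0\le\tau\le t_0$, $0\le\tau'\le1$ and $\tau''\ge0$. Up to a symmetric tensor whose norm is bounded by a constant $C$ depending only on $g$, the tensor $Q(\tilde g,\sigma)$ equals
$$\Big(L^2-\frac{\tau''}{2}\tr\dot g\Big)dt^2-\frac12\Big(\tau''+\tau'\frac{\sigma'}{\sigma}\Big)\dot g .$$
Moreover $\Delta_{\tilde g}\sigma=-L^2\sigma+\frac12\sigma'\tau'\tr\dot g$. Fix $L$ with $L^2>C$. Then $(\tilde g,\sigma)$ satisfies \eqref{positive} wherever $\sigma>0$, $\sigma'>0$ and
\begin{equation}\label{collar}
\tau''+\tau'\frac{\sigma'}{\sigma}>\frac C\kappa .
\end{equation}

\emph{Step 1: changing the function.} Choose $t_1\le t_0$ so small that $2Lt_1<\pi/2$ and $L\cot(2Lt_1)>C/\kappa$. Take $\tau(t)=t$ in \eqref{collar}. We see that $(g,\sigma)$ satisfies \eqref{positive} on $0<t\le t_1$, for every $a\in[0,t_1]$.

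Choose $\varepsilon>0$ with $2\varepsilon\max u<\sin(Lt_1)/L$. Let $\mu$ be smooth and concave, with $\mu(x)=x$ for $x\le1/2$ and $\mu(x)=1$ for $x\ge2$. The function $\Phi(x,y)=y\mu(x/y)$ is concave, homogeneous of degree one, and nondecreasing in each variable. Put $\tilde u=\Phi(\sigma,\varepsilon u)$ on $t\le t_1$ and $\tilde u=\varepsilon u$ elsewhere. This function is smooth. On the collar,
$$\tilde u=\Phi_x\,\sigma+\Phi_y\,\varepsilon u,\qquad\nabla^2\tilde u\le\Phi_x\nabla^2\sigma+\Phi_y\nabla^2(\varepsilon u).$$
The inequalities $u\Ric_g-\nabla^2u>0$ and $\Delta u<0$ are linear in $u$. Hence $(g,\tilde u)$ satisfies \eqref{positive} on the interior of $W$.

\emph{Step 2: changing the metric.} Let $\delta>0$ be small and let $a\in\{0,\delta\}$. Then $\tilde u=\sigma$ and $\sigma'/\sigma\ge1/(4\delta)$ on $0<t\le\delta$. On this collar replace $g$ by $\tilde g$ with $\tau=\tau_\delta$. The left side of \eqref{collar} is at least
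$$\frac1\delta\min_{[0,1]}\Big(\tau_1''+\frac{\tau_1'}{4}\Big),$$
and this minimum is positive. So for small $\delta$ the pair $(\tilde g,\tilde u)$ satisfies \eqref{positive} wherever $\tilde u>0$. The corresponding Ricci curvatures have a uniform positive lower bound.

Since $\tau_\delta$ is even, $\tilde g$ is smooth on the double. The choice $a=\delta$ proves Lemma \ref{mirror}. For $a=0$, the metric $\tilde g+\tilde u^2d\theta^2$ equals
$$dt^2+L^{-2}\sin^2(Lt)\,d\theta^2+g_{\tau_\delta(t)}$$
near $t=0$. This extends smoothly over $\partial W\times D^2$, with $(t,\theta)$ as polar coordinates on the disk. This proves Theorem \ref{closing}.
\end{proof}

\section{Removing Handles}\label{app:handles}

Removing a handle of index $q+1$ amounts to deleting a tubular neighborhood of its cocore, a disk of codimension $q+1$. The boundary of a thin tube is concave, and we must make it convex. We first put the metric near the cocore into a normal form with very large Ricci curvature. We then insert a small copy of a fixed neck.

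\subsection{The Neck}

Fix $q\ge2$. For positive functions $\beta,h$ of one variable, put $b=\beta'/\beta$, $y=h'/h$, and
$$\mathsf R=-q\frac{\beta''}{\beta}-\frac{h''}{h},\qquad
\mathsf T=-\frac{\beta''}{\beta}+(q-1)\frac{1-\beta'^2}{\beta^2}-by,\qquad
\mathsf S=-\frac{h''}{h}-qby .$$
These are the Ricci curvatures of $dr^2+\beta^2ds_q^2+h^2d\theta^2$.

\begin{lemma}\label{neck}
For every $\lambda\in(0,1)$ there are smooth positive functions $\beta,h$ on an interval $[r_-,r_+]$ such that:
\begin{enumerate}
\item $\mathsf R>0$, $\mathsf T>0$ and $\mathsf S\ge0$;
\item $y\ge0$ and $qb+y>0$;
\item $\beta'(r_-)<0$;
\item near $r_+$ we have $h=1$, $\beta''<0$ and $\lambda<\beta'<1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\mu\in(\lambda,1)$ and $\alpha$ with $q-1<\alpha<(q-1)/\mu^2$. As in \cite{SY}, let $\beta$ solve
$$\beta''=\tfrac12\alpha\mu^2\beta^{-\alpha-1},\qquad\beta(0)=1,\qquad\beta'(0)=0 .$$
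Then $\beta'^2=\mu^2(1-\beta^{-\alpha})$ and $\beta'''=-(\alpha+1)\beta'\beta''/\beta$. On $[0,\infty)$ the function $\beta'$ increases to $\mu$, and $\beta''$ decreases. Fix $R>0$ with $\beta'(R)>\lambda$. Put $h(r)=\beta'(r+a)$ for a small $a>0$, so that $h>0$ and $h'>0$ on $[0,R]$.

We check that (1) and (2) hold strictly on $[0,R]$. Property (2) is clear. Since $\alpha+1>q$, for small $a$ we have
$$\mathsf R=(\alpha+1)\frac{\beta''}{\beta}(r+a)-q\frac{\beta''}{\beta}(r)>0 .$$
We have $0\le\beta'(r)<\beta'(r+a)$ and $\beta(r+a)\le(1+a)\beta(r)$. So if $q(1+a)\le\alpha+1$, then
$$\mathsf S=y\Big((\alpha+1)\frac{\beta'}{\beta}(r+a)-q\frac{\beta'}{\beta}(r)\Big)>0 .$$
Finally $\beta'(r)y(r)\le\beta''(r+a)\le\beta''(r)$, and therefore
\begin{align*}
\beta^2\mathsf T\ge(q-1)(1-\beta'^2)-2\beta\beta''&=(q-1)(1-\mu^2)-(\alpha-q+1)\mu^2\beta^{-\alpha}\\
&\ge q-1-\alpha\mu^2>0 .
\end{align*}
By continuity these strict inequalities persist on $[r_-,R]$ for some $r_-\in(-a,0)$. This gives (3).

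To arrange (4), let $r_+=R+3\epsilon$ and modify the functions for $r\ge R$ by
$$\tilde\beta''=\chi_1\beta''-(1-\chi_1),\qquad\tilde h'=\chi_2h' .$$
Here $\chi_1$ and $\chi_2$ are smooth nonincreasing cutoffs that fall from $1$ to $0$ on $[R,R+\epsilon]$ and on $[R+\epsilon,R+2\epsilon]$ respectively. On $[R,r_+]$ the functions $\tilde\beta$, $\tilde\beta'$ and $\tilde h$ are within $O(\epsilon)$ of the original ones. Furthermore
$$\tilde\beta''\le\beta'',\qquad0\le\tilde h'\le h',\qquad\tilde h''\le\chi_2h''\le0 .$$
For small $\epsilon$ it follows that (2) holds and $\mathsf T>0$. Likewise $\mathsf R>0$ on $[R,R+\epsilon]$, where $\tilde h=h$. Beyond this interval, $\mathsf R>0$ because $\tilde\beta''=-1$. Lastly,
$$\tilde h''+q\frac{\tilde\beta'}{\tilde\beta}\tilde h'\le\chi_2\Big(h''+q\frac{\tilde\beta'}{\tilde\beta}h'\Big)\le0,$$
so $\mathsf S\ge0$. Dividing $\tilde h$ by $\tilde h(r_+)$ gives (4).
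\end{proof}

\subsection{Normal Coordinates}

Let $(g,u)$ on $W^m$ be as in Lemma \ref{mirror}. Let $K\subset W$ be a properly embedded disk of dimension $j$ and codimension $q+1\ge3$. We allow $j=0$, in which case $K$ is an interior point.

After an isotopy, $K$ is a union of geodesics normal to $\partial W$ near its boundary. The double of $K$ is then smooth. Choose an orthonormal frame of the normal bundle of $K$ that is parallel along those geodesics. The normal exponential map identifies a neighborhood of $K$ with $K\times\{x\in\R^{q+1}:|x|\le r_0\}$, and these coordinates extend by reflection to the double. Write $r=|x|$, and let $g_K$ and $u_K$ be the restrictions of $g$ and $u$ to $K$.

\begin{lemma}\label{normal}
There are $\eta\in(0,1)$ and a Ricci-positive metric $\tilde g+\tilde u^2d\theta^2$ on $(W\setminus K)\times S^1$ such that $\tilde g$ is smooth on the double of $W\setminus K$, and for small $r$
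$$\tilde g+\tilde u^2d\theta^2=e^{-2\eta r}\big(dr^2+r^2ds_q^2+g_K+u_K^2d\theta^2\big).$$
\end{lemma}

\begin{proof}
Put $G=g+u^2d\theta^2$ and $G_0=|dx|^2+g_K+u_K^2d\theta^2$. These smooth metrics agree along $x=0$. We interpolate between them with a logarithmic cutoff, a standard device (see for instance \cite{BH}). Given $\delta\in(0,1)$ and $r_1<r_0/2$, let $\chi(r)\in[0,1]$ vanish near $0$, equal $1$ for $r\ge r_1$, and satisfy $|r\chi'|+|r^2\chi''|\le\delta$. Put $G_\delta=G_0+\chi(G-G_0)$.

Below, $C$ denotes constants independent of $\delta$, $r_1$ and $\eta$. In fixed coordinates,
$$|G_\delta-G_0|\le Cr,\qquad|\partial G_\delta|\le C,\qquad|\partial^2G_\delta|\le C(1+\delta/r).$$
Hence, with respect to $G_\delta$,
$$|\Ric|\le C(1+\delta/r),\qquad\nabla^2r\ge-CG_\delta,\qquad\Delta r\ge q/r-C .$$

Fix a smooth function $\zeta(r)$ that equals $r$ for $r\le r_0/2$ and vanishes near $r_0$. Put $w=-\eta\zeta$, extended by zero. In dimension $n=m+1$ we have
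$$\Ric_{e^{2w}G_\delta}=\Ric_{G_\delta}-(n-2)(\nabla^2w-dw\otimes dw)-\big(\Delta w+(n-2)|dw|^2\big)G_\delta .$$
Where $r\ge r_1$, this is at least $\Ric_G-C\eta\,G$. Fix $\eta$ so small that this is positive. Where $0<r\le r_1$, it is at least
$$\Big(\frac{q\eta-C\delta}{r}-C\Big)G_\delta,$$
which is positive once $\delta$ and $r_1$ are small. The metric $e^{2w}G_\delta$ has the required form, and each change to $g$ commutes with the reflection.
\end{proof}

\subsection{Proof of Theorem \ref{handles} and Proposition \ref{start}}

\begin{proof}[Proof of Theorem \ref{handles}]
By induction we may assume that there is a single handle. Then $W'$ is diffeomorphic to the complement in $W$ of a tubular neighborhood of the cocore $K$, with corners rounded. Apply Lemmas \ref{mirror} and \ref{normal}, and put $t=(1-e^{-\eta r})/\eta$. On some interval $0<t\le t_1$ the resulting pair is
\begin{equation}\label{model}
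g=dt^2+\beta^2ds_q^2+\phi^2g_K,\qquad u=\phi\,h\,u_K,
\end{equation}
with $\phi=1-\eta t$, $h=1$ and $\beta=\beta_0:=re^{-\eta r}$. As a function of $t$,
$$\beta_0(0)=0,\qquad\beta_0'=1-\eta r,\qquad\beta_0''=-\eta e^{\eta r}<0 .$$
We take $t_1$ so small that $\phi\ge1/2$ and $\beta_0'\ge1/2$ on $(0,t_1]$. We will keep $\phi$ and change $\beta$ and $h$.

Put $p=\eta/\phi$. Let $v$ and $X$ be unit vectors tangent to $S^q$ and $K$ respectively. For arbitrary $\beta(t)$ and $h(t)$ in \eqref{model}, the warped product formulas give
\begin{equation}\label{curv}
\begin{aligned}
Q(\partial_t,\partial_t)&=\mathsf R+2py,\\
Q(v,v)&=\mathsf T+(j+1)pb,\\
Q(X,X)&=p(qb+y)-jp^2+Q(g_K,u_K)(X,X),\\
Q(\partial_t,X)&=-y\,X(u_K)/u_K,\\
-\Delta u/u&=\mathsf S+p\big(qb+(j+2)y\big)-jp^2-\Delta_{g_K}u_K/(\phi^2u_K),
\end{aligned}
\end{equation}
and $Q(\partial_t,v)=Q(v,X)=0$. We will always have $1/2\le\phi\le2$. So $p$ lies in $[\eta/2,2\eta]$, and the quantities formed from $g_K$ and $u_K$ are bounded by a fixed constant.

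\emph{Step 1: a cone angle.} Let $\chi(t)$ be a cutoff equal to $0$ for $t\le t_1/3$ and to $1$ for $t\ge2t_1/3$. Replace $\beta_0$ by $(\lambda+(1-\lambda)\chi)\beta_0$. Fix $\lambda<1$ so close to $1$ that \eqref{positive} still holds on $[t_1/3,t_1]$. On $(0,t_1/3]$ we now have $\beta=\lambda\beta_0$. There the only entry of \eqref{curv} that has changed is $Q(v,v)$, and it has increased.

\emph{Step 2: inserting the neck.} Let $\hat\beta,\hat h$ be given by Lemma \ref{neck} for this $\lambda$. For small $s>0$, define $t_+=O(s)$ by $\lambda\beta_0(t_+)=s\hat\beta(r_+)$, and put $t_-=t_+-s(r_+-r_-)$. Discard the region $t<t_+$. In its place attach $[t_-,t_+]\times S^q\times K$, equipped with the pair \eqref{model} for
$$\beta(t)=s\,\hat\beta\Big(r_++\frac{t-t_+}{s}\Big),\qquad h(t)=\hat h\Big(r_++\frac{t-t_+}{s}\Big).$$
The number $t_-$ may be negative. On the new region there are constants $c,C>0$, independent of $s$, such that
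$$\mathsf R,\mathsf T\ge\frac{c}{s^2},\qquad\mathsf S\ge0,\qquad|b|\le\frac Cs,\qquad0\le y\le\frac Cs,\qquad qb+y\ge\frac cs .$$
By \eqref{curv}, for small $s$ and with new constants,
$$Q(\partial_t,\partial_t),\ Q(v,v)\ge\frac{c}{s^2},\qquad Q(X,X),\ -\frac{\Delta u}{u}\ge\frac cs,\qquad|Q(\partial_t,X)|\le\frac Cs .$$
Since $c^2s^{-3}>C^2s^{-2}$ for small $s$, the pair satisfies \eqref{positive}.

Near $t_+$ we have $h=1$. There $\beta$ is the minimum of two smooth functions $\beta_1,\beta_2$ with negative second derivatives, because its left slope exceeds $\lambda$ and its right slope is less than $\lambda$. Replace it by
$$\tfrac12\big(\beta_1+\beta_2-\tau_\delta(\beta_1-\beta_2)\big)$$
with $\delta$ small. On the affected interval $y=0$, $\beta''<0$, $\lambda/2\le\beta'<1$ and $\beta=O(s)$. So $\mathsf R>0$, $\mathsf T>0$, $\mathsf S=0$ and $b\ge c/s$. By \eqref{curv}, \eqref{positive} holds there as well.

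\emph{Step 3: the boundary.} The new face $t=t_-$ has outward normal $-\partial_t$. Its principal curvatures are $-b(t_-)>0$ along $S^q$ and $p>0$ along $K$, so it is convex. The metric $g$ is still smooth under reflection across the remaining part of $\partial W$. That face is therefore totally geodesic and orthogonal to the new one.

Multiply $g$ by $e^{2\epsilon\psi}$, where $\psi$ has positive outward derivative on the old face. For small $\epsilon$, both faces are convex and \eqref{positive} still holds.

It remains to round the corner, if there is one. Near it, choose defining functions $\rho_1,\rho_2\ge0$ of the two faces. Because the faces are convex, replacing $\rho_i$ by $\rho_i-A\rho_i^2$ with $A$ large makes $\nabla^2\rho_i<0$ near the corner. Put
$$\rho=\rho_1+\rho_2-\tau_\delta(\rho_1-\rho_2).$$
Near the corner its gradient is nonzero, and
$$\nabla^2\rho\le(1-\tau_\delta')\nabla^2\rho_1+(1+\tau_\delta')\nabla^2\rho_2<0 .$$
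For small $\delta$, the set $\{\rho<0\}$ is a small neighborhood of the corner. Deleting it leaves a manifold diffeomorphic to $W'$ with smooth convex boundary, and the restriction of $(g,u)$ is a page metric.
\end{proof}

\begin{proof}[Proof of Proposition \ref{start}]
Let $K$ be a point of $V$ and let $q=m-1$. Apply the proof of Lemma \ref{normal} to the Ricci-positive metric of $V$ in place of $G$. We obtain a Ricci-positive metric on $V\setminus K$ that equals $dt^2+\beta_0^2ds_q^2$ near $K$.

Change $\beta$ as in Steps 1 and 2 above, and put $u=h$, extended by $1$. On the neck, the eigenvalues of $Q(g,u)$ are $\mathsf R$ and $\mathsf T$, and $-\Delta u/u=\mathsf S$. Elsewhere $Q(g,u)=\Ric_g>0$. So $Q(g,u)>0$ and $\Delta u\le0$ everywhere, and the boundary sphere $t=t_-$ is convex. Finally, let $v$ solve $\Delta v=-1$ with zero boundary values. Then $(g,u+\epsilon v)$ is a page metric for small $\epsilon>0$.
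\end{proof}

\end{document}
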